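\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[equation]{Example}

\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ot}{\otimes}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\w}{\omega}
\newcommand{\g}{\mathfrak g}
\newcommand{\uu}{\mathfrak u}
\newcommand{\hu}{\hat{\mathfrak u}}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\ff}{\mathbf f}
\newcommand{\fB}{\mathfrak B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CF}{\mathcal F}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\urs}{\mathfrak u_{r,s}(\mathfrak{sl}_n)}
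\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[CLASSIFICATION OF TWISTING ELEMENTS]
{FINITE QUANTUM GROUPS, \\ BELAVIN--DRINFELD TRIPLES, and \\
the CLASSIFICATION OF TWISTING ELEMENTS}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We classify the invertible twisting elements of restricted two-parameter
quantum groups, and of small quantum groups of every type, at roots of unity
of odd order apart from a few small values. Up to gauge equivalence and the
action of an algebraic group, they are given by alternating bicharacters and
Belavin--Drinfeld triples. This answers a question of Davydov, Etingof,
Nikshych, and Negron. We also find all universal deformation formulas based on
these two-parameter quantum groups, and show that the classification fails at
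cube roots of unity.
\end{abstract}

\maketitle

\section{Introduction}

A twisting element of a bialgebra modifies the products of all its module
algebras at once. A formal family of such elements is a universal deformation
formula in the sense of Giaquinto and Zhang \cite{GZ}. Benkart and Witherspoon
\cite{BW2} studied these notions for the restricted two-parameter quantum
groups $\urs$. Under a coprimality condition, they proved that a factor
$R_{f,e}$ of the $R$-matrix is a twisting element. In one small case they
inserted a deformation parameter into it and recovered the formula of
\cite{CGW}. In general they had to pass to the infinite-dimensional quantum
group and to a special category of modules. This leaves the problem of finding
all twisting elements and all deformation formulas for $\urs$.

The same problem has been posed for Lusztig's small quantum group
$\uu_q(\g)$. Belavin and Drinfeld \cite{BD} solved its classical counterpart
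in terms of triples on the Dynkin diagram. Building on \cite{ESS,EN}, Negron
\cite{N1} attached twisting elements of $\uu_q(\g)$ to such triples when $\g$
is simply laced. The simply connected group $G$ of $\g$ acts on the set of
gauge classes of twisting elements \cite{AG}. Davydov, Etingof, and Nikshych
\cite{DEN} and Negron \cite{N1,N2} asked whether every class is a
$G$-translate of a Belavin--Drinfeld twist. Negron \cite{N2} proved the
analogous statement for the Borel subalgebra, where no triples occur. For
$\mathfrak{sl}_2$, all exact module categories are treated in \cite{NSS}.

Our main result, Theorem \ref{thm:main}, answers this question. It concerns
Hopf algebras $\uu(A)$ attached to a simple Lie algebra of any type and a
finite abelian group $A$ with a symmetric bicharacter. In Section 2 we define
them and show that they include $\uu_q(\g)$ and, up to twisting, $\urs$. Each
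alternating bicharacter $\beta$ of $A$ determines a Belavin--Drinfeld triple,
with graph $\Sigma(\beta)$, and we construct a twisting element
$J_{\beta,\Sigma}$ for every subset $\Sigma\subseteq\Sigma(\beta)$. The
theorem states that \emph{every invertible twisting element is gauge
equivalent to a $G$-translate of exactly one $J_{\beta,\Sigma}$.}

For the proof we regard a twisting element as a commutative algebra in the
Drinfeld center, on which $G\times G$ acts. In Section 3 we use the divided
power algebra to put such an algebra in general position. In Section 4 we find
generators and relations for it. In Section 5 we compare two determinants to
pass from $G\times G$ back to $G$. The plan is modeled on the theory of
Lagrangian subalgebras of $\g\oplus\g$ (see \cite{EL}) and on the local
structure of spherical varieties \cite{BLV}. The relations in Section 4 are of
the kind called linking and root vector relations in \cite{AS}, and the idea of
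removing the latter by a unipotent group appears in \cite{N2}. For Lagrangian
algebras in general finite tensor categories, see \cite{SY}.

In Section 6 we classify universal deformation formulas. Those based on $\urs$
depend freely on $n(n-1)$ power series. We also locate $R_{f,e}$ in the
classification and deduce that it is not a specialization of any polynomial
deformation formula. Finally we show that the main theorem is false for
$\mathfrak{sl}_3$ when the order $\ell$ of the root of unity is $3$. We do not
treat even $\ell$, the other values excluded in (\ref{ell}), or noninvertible
twisting elements.

Throughout, $\K$ is an algebraically closed field of characteristic $0$.
Fractional powers in a group of odd order are taken inside that group.

\section{Twisting elements and finite quantum groups}

Let $H$ be a finite-dimensional Hopf algebra. By a \emph{twisting element} we
mean an invertible $J\in H\ot H$ with
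$(\epsilon\ot\id)(J)=1=(\id\ot\epsilon)(J)$ and
$$\bigl[(\Delta\ot\id)(J)\bigr](J\ot1)=\bigl[(\id\ot\Delta)(J)\bigr](1\ot J).$$
It is \emph{gauge equivalent} to $\Delta(v)^{-1}J(v\ot v)$ for each unit $v$
with $\epsilon(v)=1$, and $\Tw(H)$ denotes the set of classes. If $H^J$ is $H$
with coproduct $J^{-1}\Delta(\cdot)J$, then $F\mapsto JF$ identifies
$\Tw(H^J)$ with $\Tw(H)$. A \emph{universal deformation formula} based on $H$
is a twisting element of $H[[t]]$ congruent to $1\ot1$ modulo $t$. Two formulas
are \emph{equivalent} if they are gauge equivalent through some
$v\equiv1\bmod t$.

A nonzero $H$-module algebra $O$ is \emph{Galois} if the map
\begin{equation}\label{can}
O\ot O\to\Hom(H,O),\qquad v\ot w\mapsto\bigl(h\mapsto v(h.w)\bigr),
\end{equation}
is bijective. Let $O_J$ be $H^*$ with $(h.\varphi)(x)=\varphi(xh)$ and
$(\varphi\psi)(x)=(\varphi\ot\psi)(J^{-1}\Delta(x))$. We use the following
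standard facts \cite{S}. The assignment $J\mapsto O_J$ is a bijection from
$\Tw(H)$ to the set of isomorphism classes of Galois algebras. A Galois algebra
has invariants $\K$ and no nonzero proper stable ideals. Tensor
autoequivalences of $\Rep H$ preserve Galois algebras. The automorphisms of
$O_J$ correspond to the group-like elements of $H^J$.

Let $\g$ be a simple Lie algebra with positive roots $\Phi^+$, simple roots
$\alpha_i$ ($i\in I$), Cartan matrix $(a_{ij})$, root lattice $Q$, and weight
lattice $P$. Normalize the form so that $(\alpha_i,\alpha_i)=2d_i$, with
$d_i=1$ for short roots. Let $q$ be a primitive $\ell$th root of unity, put
$q_i=q^{d_i}$, and assume
\begin{equation}\label{ell}
\begin{gathered}
\ell\text{ is odd and }\ell\ge5,\qquad
\ell\neq5\text{ in types B, C, F},\\
\ell\ne7\text{ and }3\nmid\ell\text{ in type G}.
\end{gathered}
\end{equation}
These are the hypotheses of \cite{N2}. For $i\ne j$, the degree
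$\nu=(1-a_{ij})\alpha_i+\alpha_j$ of a Serre relation has
$(\nu,\nu)=2(d_i+d_j-(\alpha_i,\alpha_j))$, so (\ref{ell}) gives
\begin{equation}\label{serre}
q^{(\nu,\nu)}\neq1.
\end{equation}

Let $A$ be a finite abelian group of odd order with a nondegenerate symmetric
bicharacter $\la\ ,\ \ra$ and a homomorphism $Q/\ell Q\to A$ such that
$\la\alpha_i,\alpha_j\ra=q^{(\alpha_i,\alpha_j)}$. Let $\uu^0$ be the Hopf
algebra of functions on $A$, and put $K_i=\la\alpha_i,\cdot\,\ra\in\uu^0$. A
$\uu^0$-module is a space graded by \emph{weights} in $A$. Let $\uu^+$ and
$\uu^-$ be generated by the $E_i$ and the $F_i$, respectively, subject to the
quantum Serre relations and the vanishing of $\ell$th powers of root vectors.
The Hopf algebra $\uu=\uu(A)=\uu^-\uu^0\uu^+$ is defined by requiring $E_i$ and
$F_i$ to shift weights by $\alpha_i$ and $-\alpha_i$, together with
\begin{equation}\label{rels}
\begin{gathered}
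[E_i,F_j]=\delta_{ij}\frac{K_i-K_i^{-1}}{q_i-q_i^{-1}},\\
\Delta(E_i)=E_i\ot1+K_i\ot E_i,\qquad \Delta(F_i)=F_i\ot K_i^{-1}+1\ot F_i.
\end{gathered}
\end{equation}
Its dimension is $\ell^{2|\Phi^+|}|A|$. If $\ell$ is prime to $\det(a_{ij})$,
we may take $A=Q/\ell Q$, and then $\uu=\uu_q(\g)$.

The category $\Rep\uu$ is braided. On vectors $v,w$ of weights $a,b$ the
braiding is
\begin{equation}\label{braid}
\begin{gathered}
v\ot w\mapsto\la a,b\ra^{-1}\Theta(w\ot v),\\
\Theta=1\ot1-\sum_i(q_i-q_i^{-1})F_i\ot E_i+\cdots\in\uu^-\ot\uu^+,
\end{gathered}
\end{equation}
where the omitted terms have degrees $(-\nu,\nu)$ with $\nu$ of height at least
$2$ \cite[Ch.~32]{L3}. Since $\la\ ,\ \ra^2$ is nondegenerate, this braided
category is factorizable (see \cite{LW}). We call a module algebra
\emph{commutative} if its product is invariant under the braiding.

An alternating bicharacter $\beta$ of $A$ gives a twisting element
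$J_\beta=\beta^{-1/2}\in\uu^0\ot\uu^0$. We set
\begin{equation}\label{sigma}
\Sigma(\beta)=\{(i,j)\in I\times I\mid
\beta(\alpha_i-\alpha_j,\cdot\,)=\la\alpha_i+\alpha_j,\cdot\,\ra\}.
\end{equation}

For $\urs$ we use the generators $e_i,f_i,\w_i,\w_i'$ and the relations of
\cite[\S3]{BW2}. As there, $r=\theta^y$ and $s=\theta^z$ with $\theta$ a
primitive $\ell$th root of unity.

\begin{prop}\label{prop:urs}
Suppose that $\ell$ is odd and $\gcd(y-z,\ell)=\gcd(n,y+z,\ell)=1$. Then
$\urs\cong\uu(A)^{J_\beta}$ for $\g=\mathfrak{sl}_n$, $q=(r/s)^{1/2}$, a group
$A\cong(\Z/\ell)^{2(n-1)}$, and a bicharacter $\beta=\beta_{r,s}$ with
$\Sigma(\beta)=\emptyset$.
\end{prop}

The first gcd condition says that $r/s$ has order $\ell$. The Hopf pairing of
\cite{BW2} can be nondegenerate only in this case, since $e_i^k$ lies in its
radical when $(r/s)^k=1$. The second condition follows from the coprimality
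condition of \cite{BW2}.

\begin{proof}
Let $\Gamma$ be the group generated by the $\w_i,\w_i'$, let $A$ be its
character group, and let $\alpha_j\in A$ be the weight of $e_j$. Put
$K_i=(\w_i/\w_i')^{1/2}$ and $\lambda_i=(\w_i\w_i')^{1/4}$. Then
$\alpha_j(K_i)=q^{(\alpha_i,\alpha_j)}$ and
$\alpha_j(\lambda_i)=\alpha_i(\lambda_j)^{-1}$.

Work modulo a prime dividing $\ell$. If $\sum m_k\epsilon_k\in Q$ vanishes in
$A$, then $ym_i+zm_{i+1}=zm_i+ym_{i+1}=0$ for all $i$. So all the $m_i$ equal
some $m$ with $(y+z)m=nm=0$, and $m=0$. Hence the $\alpha_i$ are part of a
basis of $A$, and there is an alternating $\beta$ with
$\beta(\alpha_i,\cdot\,)=\lambda_i^{-2}$.

Similarly, $\la\alpha_i,\cdot\,\ra=K_i$ prescribes a symmetric bicharacter
except on a complement of the span of the $\alpha_i$. To choose it
nondegenerate we may again work modulo a prime, by the Chinese remainder
theorem. Write the span as $V_0\oplus V_1$, where $V_1$ is its radical, and
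take the complement orthogonal to $V_0$. As the $K_i$ are independent, the
complement splits as $V_1'\oplus V_2$, with $V_1'$ dual to $V_1$ and $V_2$
orthogonal to $V_1$. Make the form nondegenerate on $V_2$ and trivial on
$V_1'\times(V_1'\oplus V_2)$.

Now identify $\K\Gamma$ with $\uu^0$ and substitute $e_i=E_i\lambda_i$ and
$f_i=\frac{q-q^{-1}}{r-s}F_i\lambda_i$. This turns the relations of $\urs$ into
those of $\uu(A)$, and its coproduct into $J_\beta^{-1}\Delta(\cdot)J_\beta$.
Condition (\ref{sigma}) becomes $\w_i=\w_j'$, which never holds.
\end{proof}

\section{Module algebras for infinite quantum groups}

Let $X$ be the group of pairs $(\lambda,a)\in P\times A$ with
$\la\alpha_i,a\ra=q^{(\alpha_i,\lambda)}$ for all $i$. It contains $Q$ and maps
onto $A$ with kernel $\ell P$. Let $U$ be Lusztig's divided power algebra. Let
$\CC$ be the category of integrable $U$-modules with an $X$-grading that
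refines the $P$-grading and for which $E_i^{(k)}$, $F_i^{(k)}$ have degrees
$k\alpha_i$, $-k\alpha_i$. Its objects are $\uu$-modules, and it is braided by
(\ref{braid}). Let $\CO$ be the Hopf algebra whose comodule category is $\CC$.
We will need three known facts.

\begin{itemize}
\item[(Q1)] The objects on which $\uu$ acts trivially are the rational
$G$-modules, with weights multiplied by $\ell$. The $\uu$-invariants of any
object form a subobject. Every simple $\uu$-module is the restriction of an
object of $\CC$. The augmentation ideal $\uu^+_+$ satisfies
$U^+\uu^+_+=\uu^+_+U^+$, and the quotient of $U^+$ by this ideal is the
enveloping algebra of the positive unipotent subgroup $N^+$, generated by the
$E_i^{(\ell)}$ \cite{L1,L2}.

\item[(Q2)] Regard $\K[G]$ as an algebra in $\CC$ by left translation. The
functor $\Ind V=(\CO\ot V)^{\uu}$ is a braided tensor equivalence from
$\Rep\uu$ to the finitely generated $\K[G]$-modules in $\CC$. These modules are
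vector bundles, and the inverse functor is the fiber at $1$. Writing $g\cdot V$
for the fiber of $\Ind V$ at $g$ defines an action of $G$ by braided
autoequivalences \cite{AG}, \cite[\S2.3]{DEN}.

\item[(Q3)] Let $\CF$ be the free algebra on elements $x_i$ of degree
$-\alpha_i$, with $U^+$ acting by $E_jx_i=\delta_{ij}$ and $E_j^{(k)}x_i=0$ for
$k>1$. The Serre elements are invariant, and the quotient $\ff$ by them is the
graded dual of $U^+$ \cite{DL}, \cite[\S4]{N2}. Thus $\ff^{\uu^+}=\K[N^+]$,
with $U^+$ acting by translation. This subalgebra is central, and the quotient
of $\ff$ by its augmentation ideal is $\fB=(\uu^+)^*$. The kernel $\CJ$ of
$\CF\to\fB$ is also the ideal of relations of $\uu^-$. It is unchanged on
reversing words or replacing $q$ by $q^{-1}$.
\end{itemize}

The references use the grading by $P$. The finer grading does not affect (Q1),
since an object of $\CC$ is a direct sum of ordinary $U$-modules, one for each
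coset of $Q$ in $X$. By (Q1), the surjection $\CO\to\uu^*$ has the central Hopf
subalgebra $\K[G]$ as its coinvariants. So $\CO$ is finite projective over
$\K[G]$ \cite[Thm.~8.3.1]{M}, and (Q2) follows from \cite{T}.

Through (Q2), $G$ acts on Galois algebras, and so on $\Tw(\uu)$. The action of
the maximal torus is elementary. A character $\tau:P\to\K^\times$ acts on
$\Ind V$ through the grading. On $\K[G]$ it acts as a translation, so it
carries the fiber at $1$ to the fiber at an element $t_\tau$ of the torus. Here
$\tau\mapsto t_\tau$ is the $\ell$th power map, up to inversion. Therefore
\begin{equation}\label{torus}
t_\tau\cdot V\text{ is $V$ with $E_i,F_i$ replaced by }
\tau(\alpha_i)^{-1}E_i,\ \tau(\alpha_i)F_i.
\end{equation}

Next we double the data. By factorizability, the Drinfeld center of $\Rep\uu$
is $\Rep\hu$, where $\hu=\uu\ot\uu$ and the braiding is reversed on the second
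factor. Put $\hat\g=\g\oplus\g$, $\hat I=I\sqcup I'$, and $\hat A=A\oplus A$,
with
$$\la(a_1,a_2),(b_1,b_2)\ra=\la a_1,b_1\ra\la a_2,b_2\ra^{-1}.$$
For $i\in I$, the symbols $\alpha_i,E_i,F_i$ will refer to the first factor,
and
$$\alpha_{i'}=(0,-\alpha_i),\quad q_{i'}=q_i^{-1},\quad
E_{i'}=1\ot F_iK_i,\quad F_{i'}=1\ot K_i^{-1}E_i.$$
Then (\ref{rels}) and (\ref{braid}) hold for $\hu$, with indices in $\hat I$.
So do (Q1)--(Q3) and (\ref{torus}), for the group $\hat G=G\times G$. The
$\alpha_i$ ($i\in\hat I$) are the simple roots of a Borel subgroup $B=TN$ of
$\hat G$, with $N=N^+\times N^-$. We embed $G$ in $\hat G$ diagonally.

The forgetful functor from the center takes a $\hu$-module algebra $L$ to a
$\uu$-module algebra $L^\flat$. This is the space $L$, with $\uu$ acting
through $\Delta$ and with product
\begin{equation}\label{flat}
v*w=\la a_2,b_1\ra^{-1}\sum\bigl((1\ot\Theta'')v\bigr)\bigl((\Theta'\ot1)w\bigr).
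\end{equation}
Here $v,w$ have weights $(a_1,a_2)$, $(b_1,b_2)$, and
$\Theta=\sum\Theta'\ot\Theta''\in\uu^-\ot\uu^+$. The restriction of
$(\Ind L)^\flat$ to $G$ is a $\K[G]$-algebra in $\CC$ whose fiber at $1$ is
$L^\flat$. By (Q2),
\begin{equation}\label{equivariant}
(g\cdot L)^\flat\cong g\cdot L^\flat\qquad(g\in G).
\end{equation}

A Galois algebra has a unique structure of commutative algebra in the center,
given by the Miyashita--Ulbrich action \cite{S}. Hence $\Tw(\uu)$ is the set of
isomorphism classes of commutative $\hu$-module algebras $L$ with $L^\flat$
Galois. Each such $L$ is \emph{Lagrangian}, by which we mean that it is
commutative, $\dim L=\dim\uu$, $L^{\hu}=\K$, and its only stable ideals are $0$
and $L$. The group $\hat G$ preserves Lagrangian algebras.

Lagrangian algebras usually have many nilpotent elements, but the induced
algebras behave better.

\begin{lem}\label{lem:reduced}
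If $L$ is Lagrangian, then no nonzero element of $\CL=\Ind L$ that is
homogeneous for $X\oplus X$ is nilpotent.
\end{lem}

\begin{proof}
Here $U$ denotes the divided power algebra of $\hat\g$. Consider a graded
algebra on which $U^-$ acts locally finitely, compatibly with the coproduct.
Let $b\ne0$ be homogeneous, and let $k$ be maximal with $F_i^{(k)}b\ne0$. The
coproduct formula shows that $F_i^{(km)}(b^m)$ is a nonzero scalar times
$(F_i^{(k)}b)^m$. So if $b$ is nilpotent, finitely many such steps produce a
nonzero nilpotent homogeneous element killed by all $F_i^{(k)}$, $k>0$. The
same is true with $U^+$ in place of $U^-$.

Let $\mathcal I$ be maximal among the proper graded ideals of $\CL$ that are
stable under $U^-$. Suppose $\CL/\mathcal I$ has a nonzero nilpotent
homogeneous element. Then it has one, say $b$, killed by all $F_i^{(k)}$.
Commutativity and (\ref{braid}) give $wb\in\K^\times bw$ for every homogeneous
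$w$. Thus $b$ generates a nonzero nilpotent graded stable ideal, contrary to
maximality. So $\mathcal I$ contains every nilpotent homogeneous element of
$\CL$.

If $\CL$ had a nonzero such element, it would have one, $b$, killed by all
$E_i^{(k)}$. Then $Ub=U^-b\subseteq\mathcal I$, and $(Ub)\CL$ would be a
nonzero proper graded $U$-stable ideal. By (Q2) its fiber at $1$ would be a
nonzero proper stable ideal of $L$.
\end{proof}

A subgroup of $\hat A$ is \emph{Lagrangian} if it is isotropic of order $|A|$.

\begin{prop}\label{prop:generic}
Let $L$ be Lagrangian, and let $\Omega$ be the set of $g\in\hat G$ for which
$g\cdot L$ is free over $\hu^+$. Then $\Omega$ is open and dense, and
$B\Omega=\Omega$. There is a Lagrangian subgroup $\Lambda(L)$ such that, for
$g\in\Omega$, the weights of $(g\cdot L)^{\hu^+}$ are the elements of
$\Lambda(L)$, each occurring once. This subgroup is constant on
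$\hat G$-orbits and in connected algebraic families.
\end{prop}

\begin{proof}
The $E_i$ and $F_i$ act $\K[\hat G]$-linearly on $\CL=\Ind L$. Let
$\CK=\bigoplus_{a\in\hat A}\CK_a$ be the subalgebra $\CL^{\hu^+}$. By
(\ref{braid}),
\begin{equation}\label{normal}
bw=\la a,a'\ra^{-1}wb\qquad(b\in\CK_a,\ w\text{ of weight }a').
\end{equation}
So $\CK_0$ is central. It is graded by the lattice $\ell(P\oplus P)$, and hence
is reduced by Lemma \ref{lem:reduced}. If $\mathbb F$ is the function field of
$\hat G$, then $\CK_0\ot\mathbb F$ is a product of finite separable extensions
of $\mathbb F$. Each $F_i$ restricts to an $\mathbb F$-linear derivation from
this algebra to $\CL\ot\mathbb F$, and so vanishes on it. Therefore
$\CK_0=\CL^{\hu}=\K[\hat G]$.

If $\CK_a\ne0$, choose a nonzero homogeneous $b\in\CK_a$. Then $b^{|A|}$ is a
nonzero element of $\CK_0$, so $b$ is invertible in $\CK\ot\mathbb F$. It
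follows that these weights $a$ form a subgroup $\Lambda$, and that
$\CK_a\ot\mathbb F$ is one-dimensional for $a\in\Lambda$. Taking $w=b$ in
(\ref{normal}) gives $\la a,a\ra=1$. As $|A|$ is odd, $\Lambda$ is isotropic,
and $|\Lambda|\le|A|$.

The algebra $\hu^+$ is local and Frobenius, of dimension $\ell^{2|\Phi^+|}$. So
$\CL\ot\mathbb F$, whose socle has dimension $|\Lambda|$, embeds in a free
module of rank $|\Lambda|$. Its dimension is $\ell^{2|\Phi^+|}|A|$. Hence
$|\Lambda|=|A|$ and $\CL\ot\mathbb F$ is free. Freeness is an open condition,
and where it holds the invariants form a subbundle. This proves everything
except $B\Omega=\Omega$.

Stability under $T$ follows from (\ref{torus}). By (Q1), the coherent sheaf
$\CL/\hu^+_+\CL$ is $N$-equivariant, so its fiber dimension is constant on
$N$-orbits. This dimension equals $|A|$ exactly on $\Omega$.
\end{proof}

\section{Normal forms for Lagrangian algebras}

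For $i,j\in I$, put $\gamma_{ij}=\alpha_i+\alpha_{j'}=(\alpha_i,-\alpha_j)$.
For a Lagrangian subgroup $\Lambda$, let
$\Sigma(\Lambda)=\{(i,j)\mid\gamma_{ij}\in\Lambda\}$. Let
$A_0=\{(a,-a)\mid a\in A\}$. In the coordinates $a_1+a_2$ and $a_1-a_2$ one
sees that the Lagrangian subgroups meeting $A_0$ trivially are the graphs
$$\Lambda_\beta=\{(a_1,a_2)\mid\beta(a_1+a_2,\cdot\,)=\la a_1-a_2,\cdot\,\ra\}$$
of alternating bicharacters $\beta$, and that
$\Sigma(\Lambda_\beta)=\Sigma(\beta)$.

\begin{lem}\label{lem:BD}
The set $\Sigma(\Lambda)$ is the graph of an isometric bijection between two
sets of simple roots. If $\Lambda=\Lambda_\beta$, this bijection has no cycles,
that is, it is a Belavin--Drinfeld triple.
\end{lem}

\begin{proof}
Let $(i,j),(k,l)\in\Sigma(\Lambda)$. Isotropy gives
$(\alpha_i,\alpha_k)\equiv(\alpha_j,\alpha_l)\bmod\ell$. Applied to equal
pairs, this gives $d_i=d_j$ and $d_k=d_l$. The two inner products then lie in
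$\{2d_i,0,-d_i\}$ if $d_i=d_k$, and in $\{0,-\max(d_i,d_k)\}$ otherwise. By
(\ref{ell}) they are equal. In particular, $i=k$ if and only if $j=l$.

If $\nu$ is the sum of the simple roots in a cycle, then
$(\nu,-\nu)\in\Lambda\cap A_0$. Some $\alpha_i$ in the cycle has
$(\nu,\alpha_i)\in\{d_i,2d_i\}$, so $\nu\ne0$ in $A$.
\end{proof}

We write $\CF,\ff,\fB,\CJ$ for the objects of (Q3) attached to $I$, and
$\CF',\ff',\fB',\CJ'$ for those attached to $I'$.

\begin{prop}\label{prop:normal}
Let $L$ be Lagrangian and free over $\hu^+$, and put $\Lambda=\Lambda(L)$.
There are unique $x_i\in L$ \textup($i\in\hat I$\textup) of weight $-\alpha_i$
with $E_jx_i=\delta_{ij}$. There is a weight basis $\{e^a\}_{a\in\Lambda}$ of
$L^{\hu^+}$, unique up to a character of $\Lambda$, such that
\begin{equation}\label{Lrels}
e^ae^b=e^{a+b},\qquad e^ax_i=\la a,\alpha_i\ra x_ie^a,\qquad
x_ix_{j'}-x_{j'}x_i=c_{ij}e^{-\gamma_{ij}}.
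\end{equation}
In the last relation $i,j\in I$, and $c_{ij}=0$ unless
$(i,j)\in\Sigma(\Lambda)$. The $x_i$ define homomorphisms from $\ff$ and $\ff'$
to $L$, which take $\K[N^+]\ot\K[N^-]=\K[N]$ to scalars by evaluation at a
point $\mu\in N$. These relations define $L$ as an algebra, and
\begin{equation}\label{Faction}
(q_i-q_i^{-1})F_iw=wx_i-\la\alpha_i,b\ra^{-1}x_iw
\qquad(w\text{ of weight }b).
\end{equation}
In particular, $L$ is determined by $\Lambda$ and its \emph{parameters}
$(c,\mu)$.
\end{prop}

\begin{proof}
Since $L$ is injective over $\hu^+$, the inclusion $\K1\to L$ extends to the
two-dimensional module $\K1\oplus\K x_i$. Taking a weight component gives
$x_i$. It is unique because $\la\alpha_i,\alpha_i\ra\ne1$, so that
$-\alpha_i\notin\Lambda$. Commutativity applied to $x_i\ot w$ is formula
(\ref{Faction}).

Let $b\in L^{\hu^+}$ be a nonzero weight vector. It satisfies (\ref{normal}),
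so $bL$ is an ideal stable under $\hu^0$ and the $E_i$. By (\ref{Faction}) it
is also stable under the $F_i$. Hence $b$ is invertible. So $L^{\hu^+}$ is a
commutative twisted group algebra of $\Lambda$, and therefore is $\K\Lambda$.
This gives the first two relations. The commutator $x_ix_{j'}-x_{j'}x_i$ is
killed by every $E_k$, which gives the third. The Serre elements of $\CF$ and
$\CF'$ are also killed by every $E_k$. By (\ref{serre}) their weights are not
in $\Lambda$, so they vanish in $L$. Finally, $\K[N^\pm]$ maps to
$\hu^+$-invariants of weight $0$, that is, to scalars.

Choose graded subspaces $W\subset\ff$ and $W'\subset\ff'$ mapping
isomorphically onto $\fB$ and $\fB'$. The algebra defined by the stated
relations is spanned by the image of $W\ot W'\ot\K\Lambda$, a space of
dimension $\dim\uu$. This space embeds in $L$. Indeed, if a nonzero element of
it has top degree $k$ in the $x_i$, then by (Q3) some product of $k$ of the
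$E_i$ sends it to a nonzero element of $\K\Lambda$. As $\dim L=\dim\uu$, the
relations define $L$.
\end{proof}

There is no further constraint on $c$.

\begin{prop}\label{prop:exist}
For each Lagrangian subgroup $\Lambda$ and each $c\in\K^{\Sigma(\Lambda)}$
there is a Lagrangian algebra $L(\Lambda,c)$, free over $\hu^+$, with subgroup
$\Lambda$ and parameters $(c,1)$. Its underlying space is
$\fB\ot\fB'\ot\K\Lambda$, and its structure constants are polynomial in $c$.
\end{prop}

\begin{proof}
By the diamond lemma, the algebra defined by (\ref{Lrels}) alone is
$\CF\ot\CF'\ot\K\Lambda$ as a vector space. The overlaps $e^ax_{j'}x_i$ resolve
because $\la a,\gamma_{ij}\ra=1$ whenever $c_{ij}\ne0$. Let $\partial_i$ be the
conjugate of $E_i$ by reversal of words. For $w\in\CF$ and $w'\in\CF'$ we have
$$[w,x_{j'}]=\sum_ic_{ij}\partial_i(w)e^{-\gamma_{ij}},\qquad
[x_i,w']=\sum_jc_{ij}\partial_{j'}(w')e^{-\gamma_{ij}}.$$
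The operators $\partial_i$ preserve $\CJ$ and $\CJ'$, by (Q3). Hence
$(\CJ\ot\CF'+\CF\ot\CJ')\ot\K\Lambda$ is a two-sided ideal. Let $L$ be the
quotient by it.

The skew derivations given by $E_jx_i=\delta_{ij}$ and $E_je^a=0$ respect the
relations. They make $L$ into the tensor product $\fB\ot\fB'\ot\K\Lambda$ of
$\hu^+$-modules, which is free with socle $\K\Lambda$. Define $F_i$ by
(\ref{Faction}). Direct substitution gives the Leibniz rule for $F_i$ and the
commutation relation in (\ref{rels}).

It remains to check the relations among the $F_i$. Make
$\K\la x_i\mid i\in\hat I\ra\rtimes\hu^0$ a Hopf algebra by
$\Delta(x_i)=1\ot x_i+x_i\ot K_i$. It acts on $L\subset L\rtimes\hu^0$ by the
right adjoint action, and $x_i$ acts as $(q_i-q_i^{-1})F_i$. The ideals $\CJ$
and $\CJ'$ generate a Hopf ideal that maps to $0$ in $L\rtimes\hu^0$, so they
act as $0$. The commutator $[x_i,x_{j'}]$ is skew primitive, so it acts on $w$
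of weight $b$ by
$$w\mapsto c_{ij}\bigl(we^{-\gamma_{ij}}
-\la\gamma_{ij},b\ra^{-1}e^{-\gamma_{ij}}w\bigr)=0.$$
By (Q3), the $F_i$ satisfy all the relations of $\hu^-$.

The elements $v$ for which the product of $v\ot w$ is invariant under the
braiding for all $w$ form a subalgebra. It contains the $e^a$ by (\ref{Lrels})
and the $x_i$ by (\ref{Faction}). So $L$ is commutative. Its $\hu$-invariants
lie in $\K e^0$, and a nonzero stable ideal contains some unit $e^a$. Thus $L$
is Lagrangian.
\end{proof}

An automorphism of $L(\Lambda,c)$ fixes each $x_i$. The automorphism group
therefore consists of the characters of $\Lambda$ that are trivial on all
$\gamma_{ij}$ with $c_{ij}\ne0$. Next we compute the action of $B$ on the
parameters.

\begin{lem}\label{lem:B}
Let $L$ have parameters $(c,\mu)$. For $n\in N$, the algebra $n\cdot L$ has
parameters $(c,n\mu)$. The element $t_\tau$ replaces $c_{ij}$ by
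$\tau(\gamma_{ij})c_{ij}$ and acts on $\mu$ by conjugation.
\end{lem}

\begin{proof}
By (\ref{torus}), $t_\tau$ replaces $x_i$ by $\tau(\alpha_i)x_i$. This proves
the second statement.

Let $M$ be the restriction of $\Ind L$ to $N\subseteq\Omega$. The algebra $U^+$
acts on $M$. In each fiber, $x_i$ is the unique solution of a linear system of
constant rank, so these elements form a section $x_i\in M$. By (Q1),
$E_kE_j^{(\ell)}=\sum_ly_lE_l$, where the $y_l\in U^+$ have positive degree. So
$E_j^{(\ell)}x_i$ is killed by every $E_k$. Its weight is
$-\alpha_i\notin\Lambda$, and therefore it is $0$. It follows that
$E_j^{(k)}x_i=0$ for all $k>1$, and that the map from the free algebra on the
$x_i$ to $M$ is $U^+$-linear.

The algebra $M^{\hu^+}$ is an $N$-equivariant bundle on $N$, so the $e^a$
extend to invariant sections with the same multiplication table. Since
$[x_i,x_{j'}]$ is $U^+$-invariant, $c_{ij}$ is constant on $N$. The comorphism
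of $\mu:N\to N$ is the restriction of the $U^+$-linear map $\ff\ot\ff'\to M$ to
$\K[N]$. Hence $\mu$ is equivariant for translation.
\end{proof}

\begin{lem}\label{lem:zero}
The $\uu$-module $L(\Lambda,0)^\flat$ is projective, and its invariants have
dimension $|\Lambda\cap A_0|$. If $\Lambda=\Lambda_\beta$, then
$L(\Lambda,0)^\flat\cong O_{J_\beta}$ as module algebras.
\end{lem}

\begin{proof}
Grade $L(\Lambda,0)$ by degree in the $x_i$. For $i\in\hat I$, the operator
$E_i$ has degree $-1$ and $F_i$ has degree $1$. Let $\pi$ be the projection
onto $\K\Lambda$. Every term of (\ref{flat}) but the first raises the degree.
So $\pi$ is multiplicative for $*$, where
$e^a*e^b=\la a_2,b_1\ra^{-1}e^{a+b}$. We obtain a homomorphism of $\uu$-module
algebras
$$L(\Lambda,0)^\flat\to\Hom_{\uu^0}(\uu,\K\Lambda),\qquad
v\mapsto\bigl(h\mapsto\pi(h.v)\bigr),$$
in which $e^a$ has weight $a_1+a_2$. The two sides have equal dimension.

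For $i\in I$, the degree $-1$ parts of $\Delta(E_i)$ and $\Delta(F_i)$ are
$E_i$ and $E_{i'}$, up to group-like factors. Suppose the lowest nonzero
component of $v$ has degree $k$. Some product of $k$ of the $E_i$
($i\in\hat I$) is nonzero on this component, and the corresponding product
$h\in\uu$ has $\pi(h.v)\ne0$. So the map is bijective, and the first assertion
follows.

If $\Lambda=\Lambda_\beta$, then $(\K\Lambda,*)$ is a twisted group algebra of
$A$ with commutator
$$\la a_1,b_2\ra\la a_2,b_1\ra^{-1}=\la a_1-a_2,b_1+b_2\ra
=\beta(a_1+a_2,b_1+b_2).$$
It is therefore the Galois algebra of $J_\beta$ over $\uu^0$, and coinduction
takes it to $O_{J_\beta}$.
\end{proof}

\section{Twisting elements from Belavin--Drinfeld triples}

Fix an alternating bicharacter $\beta$. By Lemma \ref{lem:BD}, the
$\alpha_i-\alpha_j$ with $(i,j)\in\Sigma(\beta)$ are linearly independent. So
the maximal torus of the diagonal subgroup $G$ has a cocharacter $\eta$ that is
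positive on all these $\gamma_{ij}$. The Galois condition on
$L(\Lambda_\beta,c)^\flat$ is open in $c$, and it holds at $c=0$ by Lemma
\ref{lem:zero}. By (\ref{equivariant}) it is preserved by $\eta$, which
contracts every $c$ to $0$. Thus it holds for all $c$.

For $\Sigma\subseteq\Sigma(\beta)$, let $1_\Sigma$ be the indicator function of
$\Sigma$. We define $J_{\beta,\Sigma}\in\Tw(\uu)$ by
\begin{equation}\label{JBD}
O_{J_{\beta,\Sigma}}\cong L(\Lambda_\beta,1_\Sigma)^\flat.
\end{equation}
In particular, $J_{\beta,\emptyset}=J_\beta$.

Now let $L$ be any Lagrangian algebra, with subgroup $\Lambda$. Over $\Omega$
the commutators $[x_i,x_{j'}]$ are regular sections of $\Ind L$. So there is a
set $\Sigma\subseteq\Sigma(\Lambda)$ that contains the support of $c$ at every
point of $\Omega$ and equals it on a dense open subset $\Omega_0$. We call
$\Sigma$ the \emph{generic support} of $L$. The $\gamma_{ij}$ with
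$(i,j)\in\Sigma$ are linearly independent, by Lemma \ref{lem:BD}. Hence Lemma
\ref{lem:B} gives
\begin{equation}\label{open}
g\cdot L\in B\cdot L(\Lambda,1_\Sigma)\qquad(g\in\Omega_0).
\end{equation}
Put $L_0=L(\Lambda,1_\Sigma)$, and let $S\subseteq\hat G$ be the stabilizer of
its isomorphism class. This subgroup is constructible, and hence closed. Let
$\fs,\fb,\ft$ be the Lie algebras of $S,B,T$, and let $\ft_\Sigma\subseteq\ft$
be the common kernel of the $\gamma_{ij}$ with $(i,j)\in\Sigma$.

\begin{lem}\label{lem:stab}
We have $\fs+\fb=\hat\g$ and $\fs\cap\fb=\ft_\Sigma$. If $L^\flat$ is Galois,
then $\Lambda=\Lambda_\beta$ for some $\beta$.
\end{lem}

\begin{proof}
Applying (\ref{open}) to $L_0$ shows that $BS$ contains a dense open set. So
$\fs+\fb=\hat\g$. Suppose $nt_\tau\in B$ stabilizes $L_0$. By Lemma
\ref{lem:B}, comparison of $\mu$ gives $n=1$, and comparison of $c$ gives
$\tau(\gamma_{ij})^{|A|}=1$ for $(i,j)\in\Sigma$. Conversely, $t_\tau\in S$ if
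all these $\tau(\gamma_{ij})$ equal $1$. Hence $\fs\cap\fb=\ft_\Sigma$.

In an algebraic family of modules, the locus where the fiber is isomorphic to a
given projective module is open, because projective modules have no
self-extensions. So $L(\Lambda,c)^\flat\cong L(\Lambda,0)^\flat$ as
$\uu$-modules for generic $c\in\K^\Sigma$. These $L(\Lambda,c)$ lie in the
$T$-orbit of $L_0$. Therefore $(g\cdot L)^\flat\cong L(\Lambda,0)^\flat$ as
modules on a nonempty open subset of $\hat G$. If $L^\flat$ is Galois, then
$(g\cdot L)^\flat$ is free of rank one on another such subset. The two subsets
meet, and Lemma \ref{lem:zero} gives $\Lambda\cap A_0=0$.
\end{proof}

The following lemma allows us to return from $\hat G$ to $G$.

\begin{lem}\label{lem:det}
Suppose $\Lambda=\Lambda_\beta$. Then $\g\cap\fs=\g\cap\ft_\Sigma$, and this
space has dimension $|I|-|\Sigma|$. If $g\in\hat G$ and $(g\cdot L_0)^\flat$ is
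Galois, then $g\in GS$.
\end{lem}

\begin{proof}
For a positive root $\gamma$ of $\hat\g$, let $e_\gamma$ and $f_\gamma$ be root
vectors for $\gamma$ and $-\gamma$. A nonzero linear combination of the
$\gamma_{ij}$, $(i,j)\in\Sigma$, has nonzero components in both factors, so no
root vanishes on $\ft_\Sigma$. By Lemma \ref{lem:stab}, $\fs$ is spanned by
$\ft_\Sigma$ and by $\ft_\Sigma$-eigenvectors $f_\gamma+b_\gamma$, one for each
$\gamma$. Here $b_\gamma$ is a combination of those $e_{\gamma'}$ for which
$\gamma+\gamma'$ lies in the span of the $\gamma_{ij}$. The $\gamma_{ij}$ have
disjoint supports, so such a sum is a nonzero nonnegative combination of them.
Thus every term of $b_\gamma$ has larger $\eta$-degree than $f_\gamma$.

It follows that the component of lowest $\eta$-degree of any $v\in\fs$ lies in
the span of $\ft_\Sigma$ and the $f_\gamma$. If $v\in\g$, this component also
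lies in $\g$. Since $N=N^+\times N^-$, it then lies in $\g\cap\ft_\Sigma$.
Subtracting it and repeating, we get $\g\cap\fs=\g\cap\ft_\Sigma$. This is the
subspace of the Cartan subalgebra of $\g$ cut out by the independent forms
$\alpha_i-\alpha_j$, so its dimension is $|I|-|\Sigma|$. As
$\dim\fs=2|\Phi^+|+2|I|-|\Sigma|$, we conclude that $\g+\fs=\hat\g$. In
particular, $GS^\circ$ is open in $\hat G$.

We now construct two regular functions on $\hat G$. Let $\rho$ be half the sum
of the positive roots of $\hat\g$. Choose a basis $\{\xi_k\}$ of the
annihilator of $\fs$ in $\hat\g^*$. Let $\sigma(g)$ be the Gram determinant,
for the Killing form on $\g^*$, of the restrictions of the $\Ad^*(g)\xi_k$ to
$\g$. Then $\sigma$ is left $G$-invariant. It is right $S^\circ$-semi-invariant,
with weight $-4\rho$ on $\ft_\Sigma$, because
$\hat\g/\fs\cong\fb/\ft_\Sigma$. The Killing form is nondegenerate on the
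rational subspace $\g\cap\ft_\Sigma$, so $\sigma(1)\ne0$. If $\sigma(g)\ne0$,
then $\g+\Ad(g)\fs=\hat\g$. In this case $GgS$ is open, and so $g\in GS$.

For the second function, put $\CL=\Ind L_0$ and $m=\dim\uu$. The ring
$\K[\hat G]$ is factorial and its units are constant. So $\det\CL$ has a
generator $\w$, unique up to a scalar. Let $\delta(g)$ be the determinant of
the map (\ref{can}) for $(g\cdot L_0)^\flat$, computed using $\w$. It is
nonzero exactly when $(g\cdot L_0)^\flat$ is Galois, and in particular
$\delta(1)\ne0$. By (\ref{equivariant}), the zero set of $\delta$ is stable
under $G\times S^\circ$. This connected group fixes each irreducible component
of the zero set. Hence $\delta$ is left $G$-invariant and right
$S^\circ$-semi-invariant.

To find its weight, we first check that each $\tau$ fixes $\w$. Determinants
are multiplicative in exact sequences, so it suffices to check the analogous
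statement for $\Ind V$ with $V$ simple. By (Q1), $V$ extends to an integrable
module, and then $\Ind V=\K[\hat G]\ot V$. The sum of the weights of $V$ in
$P\oplus P$ is invariant under the Weyl group, and so is $0$, as required.

Consequently, (\ref{torus}) identifies the fibers at $1$ and $t_\tau$
compatibly with $\w$. Suppose $\tau(\gamma_{ij})=1$ for all $(i,j)\in\Sigma$.
Then $x_i\mapsto\tau(\alpha_i)x_i$, $e^a\mapsto e^a$ defines an isomorphism
$\psi:L_0\to t_\tau\cdot L_0$. The PBW basis of $\fB\ot\fB'$ gives
$\det\psi=\tau(\rho)^{m(\ell-1)}$. Since $\psi$ intertwines the maps
(\ref{can}), we have $\delta(t_\tau)(\det\psi)^{2m}=\delta(1)(\det\psi)^m$. So
the weight of $\delta$ on $\ft_\Sigma$ is a nonzero rational multiple of
$\rho$.

A character of $S^\circ$ is determined by its weight on $\ft_\Sigma$, because
$\fs$ is the sum of $\ft_\Sigma$ and nonzero weight spaces. Hence
$\delta^a\sigma^b$ is $G\times S^\circ$-invariant for some nonzero integers
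$a,b$. It is then a nonzero constant, as $GS^\circ$ is dense. So $\delta$ and
$\sigma$ have the same zeros, and $\delta(g)\ne0$ implies $g\in GS$.
\end{proof}

We can now prove the classification.

\begin{thm}\label{thm:main}
Assume \textup{(\ref{ell})}, and let $\uu=\uu(A)$. Then
$$\Tw(\uu)=\bigsqcup_{\beta}\ \bigsqcup_{\Sigma\subseteq\Sigma(\beta)}
G\cdot J_{\beta,\Sigma},$$
where $\beta$ runs over the alternating bicharacters of $A$. The stabilizer of
$J_{\beta,\Sigma}$ in $G$ has dimension $|I|-|\Sigma|$. The bicharacter $\beta$
is constant on every connected algebraic family of twisting elements. Under the
hypotheses of Proposition \ref{prop:urs}, and for $\ell\ge5$, multiplication by
$J_{\beta_{r,s}}^{-1}$ turns this into a classification of the twisting
elements of $\urs$.
\end{thm}

\begin{proof}
Let $J$ be a twisting element, and let $L$ be the Lagrangian algebra with
$L^\flat=O_J$. By Lemma \ref{lem:stab}, $\Lambda(L)=\Lambda_\beta$ for some
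$\beta$. If $\Sigma$ is the generic support of $L$, then (\ref{open}) gives
$L\cong g\cdot L(\Lambda_\beta,1_\Sigma)$ for some $g\in\hat G$. By Lemma
\ref{lem:det} we may take $g\in G$. So $J\in G\cdot J_{\beta,\Sigma}$, and the
stabilizer of $J$ has dimension $|I|-|\Sigma|$.

Apply this to $J=J_{\beta,\Sigma_1}$, for any
$\Sigma_1\subseteq\Sigma(\beta)$. The generic support $\Sigma$ contains
$\Sigma_1$. On the other hand, the stabilizer contains a torus of dimension
$|I|-|\Sigma_1|$, by Lemma \ref{lem:B}. Hence $\Sigma=\Sigma_1$. Thus $\beta$
and $\Sigma_1$ are recovered from the orbit, as its subgroup and its generic
support, and the union is disjoint. The Miyashita--Ulbrich action is given by
the inverse of (\ref{can}), so it depends algebraically on $J$. The assertion
on families now follows from Proposition \ref{prop:generic}.
\end{proof}

To answer the question of \cite{DEN,N1} in its original form, we identify our
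twisting elements with Negron's in the cases where his are defined.

\begin{cor}\label{cor:negron}
Let $\g$ be simply laced, and let $\ell\ge5$ satisfy the coprimality conditions
of \cite{N1} for all triples. Then every twisting element of $\uu_q(\g)$ is
gauge equivalent to a $G$-translate of a Belavin--Drinfeld twist of \cite{N1}.
\end{cor}

\begin{proof}
Let $\phi:\Gamma_1\to\Gamma_2$ be a triple, and put $k=|I|-|\Gamma_1|$. We use
the following properties of the $\ell^{k(k-1)/2}$ twists $J$ that \cite{N1}
attaches to $\phi$. Each is a sum of terms whose total degrees lie in the
monoid generated by the $\phi(\alpha)-\alpha$, $\alpha\in\Gamma_1$. Their
degree zero terms are bicharacters with pairwise distinct alternating parts.
Each $\uu^J$ has exactly $\ell^k$ group-like elements.

The element $t_\tau\in G$ multiplies a term of degree $\nu$ by $\tau(\nu)$. So
$J$ belongs to a polynomial family with coordinates
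$z_\alpha=\tau(\phi(\alpha)-\alpha)$, which the torus contracts to a twisting
element equivalent to some $J_\beta$. By openness, all the corresponding
Lagrangian algebras are free over $\hu^+$, with subgroup $\Lambda_\beta$. The
regular cocharacter taking the value $1$ on every simple root of $\g$ fixes
$J$, so $\mu=1$ by Lemma \ref{lem:B}. Thus
$O_J\cong L(\Lambda_\beta,c)^\flat$.

Each $c_{ij}^{|A|}$ is a polynomial in $z$ of weight
$|A|(\alpha_i-\alpha_j)$. Hence $c_{ij}\ne0$ forces
$\alpha_i=\phi^p(\alpha_j)$ for some $p>0$. Counting automorphisms shows that
the support $\Sigma$ of $c$ has $|\Gamma_1|$ elements. Since $\Sigma$ is the
graph of a bijection, induction from the end of each $\phi$-chain gives
$\Sigma=\{(i,j)\mid\alpha_i=\phi(\alpha_j)\}$. So
$J\in G\cdot J_{\beta,\Sigma}$.

The bicharacters $\beta$ with $\Sigma\subseteq\Sigma(\beta)$ form a coset of
the group of alternating bicharacters of
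$A/\la\phi(\alpha)-\alpha\ra\cong(\Z/\ell)^k$. There are $\ell^{k(k-1)/2}$ of
them, so all occur. By Lemma \ref{lem:BD}, every $\Sigma$ in Theorem
\ref{thm:main} comes from a triple.
\end{proof}

\section{Deformation formulas from finite quantum groups}

The normal form of Section 4 also describes formal families.

\begin{thm}\label{thm:udf}
Assume \textup{(\ref{ell})}. The equivalence classes of universal deformation
formulas based on $\uu^{J_\beta}$ are in bijection with
$\bigl(t\K[[t]]\bigr)^{2|\Phi^+|+|\Sigma(\beta)|}$. The same holds over
$\K[t]/(t^k)$, compatibly with reduction, so every formula modulo $t^k$ extends
to all orders. For $\urs$ as in Proposition \ref{prop:urs}, the number of power
series is $n(n-1)$.
\end{thm}

\begin{proof}
A formula $F$ gives a Galois algebra $O_{J_\beta F}$ over $\K[[t]]$. The
Miyashita--Ulbrich action makes it a commutative $\hu[[t]]$-module algebra $L$,
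free over $\K[[t]]$, with $L/tL=L(\Lambda_\beta,0)$. Equivalences of formulas
correspond to isomorphisms that reduce to the identity.

Freeness over $\hu^+$ lifts from $L/tL$ to $L$. The elements $e^a$ lift
uniquely subject to $e^ae^b=e^{a+b}$, since $1+t\K[[t]]$ is uniquely divisible.
The remainder of the proof of Proposition \ref{prop:normal} now applies over
$\K[[t]]$. It shows that $L$ is determined by parameters
$c\in(t\K[[t]])^{\Sigma(\beta)}$ and $\mu\in N(\K[[t]])$, with $\mu\equiv1$.
An isomorphism reducing to the identity preserves the $x_i$ and $e^a$, so these
parameters form a complete invariant.

By Lemma \ref{lem:B}, the parameters of the family
$n\cdot L(\Lambda_\beta,c)$ over $N\times\K^{\Sigma(\beta)}$ are the
coordinates on the base. Pulling back along $\K[[t]]$-points realizes every
$(c,\mu)$ by some $L$. The algebra $L^\flat$ is Galois because its reduction
is. Lifting a module generator writes it as $O_J$ with $J\equiv J_\beta$.
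Finally, $N$ is an affine space of dimension $2|\Phi^+|$. The argument over
$\K[t]/(t^k)$ is identical, and $\Sigma(\beta_{r,s})=\emptyset$.
\end{proof}

\begin{ex}
We locate the twisting element $R_{f,e}$ of \cite{BW2}. Keep the hypotheses of
Proposition \ref{prop:urs}, with $\ell\ge5$, and put $\beta=\beta_{r,s}$. The
element $J_\beta^{-1}\Theta J_\beta$ has constant term $1\ot1$, with first
factors in the subalgebra generated by the $f_i$ and second factors in that
generated by the $e_i$. It satisfies the intertwining relations of
\cite[\S4]{BW2}, which determine it. Hence it equals $R_{f,e}$, and the
corresponding element for $\uu$ is $\Theta J_\beta$.

Let $\mathsf w\in\CO^*$ be Lusztig's braid operator for the longest Weyl group
element $w_0$. It sends degree $x$ to degree $w_0x$, and
$\Delta(\mathsf w)\Theta=\mathsf w\ot\mathsf w$ \cite{KR},
\cite[5.3.4]{L3}. Therefore
$$\Theta J_\beta=\Delta(\mathsf w)^{-1}J_{w_0\beta}(\mathsf w\ot\mathsf w).$$
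The algebra $\Ind O_J$ is $\CO$ with the product dual to $J^{-1}\Delta$. Since
$\Theta$ acts trivially when either factor is a $G$-module, $\mathsf w\uu$ is
the dual space of one of its fibers. The displayed formula says that, for
$J=J_{w_0\beta}$, this fiber is $O_{\Theta J_\beta}$. So $R_{f,e}$ is a
twisting element, and it lies in the orbit labeled $(w_0\beta,\emptyset)$.

The Weyl group acts trivially on $\Gamma/\la K_j\ra$, which is a free
$\Z/\ell$-module on the $\w_j$. In this quotient $\beta(\alpha_i,\cdot\,)$
becomes $\w_i^{-1}$, while $(w_0\beta)(\alpha_i,\cdot\,)$ becomes $\w_{n-i}$.
Thus $w_0\beta\neq\beta$. By Theorem \ref{thm:main}, no connected family of
twisting elements of $\urs$ contains both $1\ot1$ and $R_{f,e}$. In particular,
$R_{f,e}$ is not a value of any universal deformation formula that is
polynomial in $t$.
\end{ex}

\begin{ex}
Theorem \ref{thm:main} fails for $\ell=3$. Take $\g=\mathfrak{sl}_3$ and the
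group $A$ that Proposition \ref{prop:urs} attaches to
$\uu_{1,\theta}(\mathfrak{sl}_3)$. Section 3, Proposition \ref{prop:exist}, and
Lemma \ref{lem:zero} remain valid. The weight $\nu=2\alpha_1+\alpha_2$ is
nonzero in $A$, and $\la\nu,\alpha_i\ra=1$ for $i=1,2$. Choose $\beta$ with
$\beta(\nu,\cdot\,)=\la\nu,\cdot\,\ra$. Then
$(\nu,0)\in\Lambda=\Lambda_\beta$. Since $\alpha_2-\alpha_1=\nu$ in $A$,
formula (\ref{sigma}) gives $\Sigma(\beta)=\emptyset$.

Put $x_{12}=x_1x_2-qx_2x_1$. Define $L_\kappa$ as we defined $L(\Lambda,0)$,
but replace the relations of $\fB$ by
$$x_{12}x_2=q^{-1}x_2x_{12},\qquad
x_1x_{12}-q^{-1}x_{12}x_1=\kappa e^{-(\nu,0)},\qquad
x_1^3=x_2^3=x_{12}^3=0.$$
The first two relations define an iterated Ore extension of $\K[e^{-(\nu,0)}]$
in which the three cubes are central. So $L_\kappa$ has the same basis as
$L_0=L(\Lambda,0)$. The $E_i$ respect the relations. For $x_{12}^3$ this
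follows from $E_1x_{12}=(1-q^2)x_2$, $E_2x_{12}=0$, and the first relation. As
before, $L_\kappa$ is free over $\hu^+$ with socle $\K\Lambda$.

Define the $F_i$ by (\ref{Faction}). The Serre elements and the $x_i^3$ are
skew primitive, so the proof of Proposition \ref{prop:exist} gives all the
relations of $\hu^-$ except the vanishing of the cube of the root vector
$F_{12}$. That cube is then a derivation commuting with the $E_i$, and so it
maps the generators into $\K\Lambda$. Grade $L_\kappa$ by $\deg x_1=1$ and
$\deg x_2=-2$, with the other generators in degree $0$. Then $F_{12}^3$ has
degree $-3$, so it kills every generator and vanishes.

Thus $L_\kappa$ is Lagrangian, with subgroup $\Lambda_\beta$. The algebra
$L_\kappa^\flat$ is Galois for $\kappa$ in a neighborhood of $0$, and hence for
all $\kappa$, by the torus action. The automorphisms of $L_1$ are the
characters of $\Lambda$ trivial on $(\nu,0)$, so there are $|A|/3$ of them,
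while $L_0$ has $|A|$. Hence the twisting element of $L_1^\flat$ is not in
$G\cdot J_\beta$, which is the only orbit in the list with subgroup
$\Lambda_\beta$.
\end{ex}

\end{document}
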